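\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{assumption}[subsubsection]{Assumption}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Qpbar}{\overline{\mathbf{Q}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
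\newcommand{\cW}{\mathcal{W}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}

\title[Local-global compatibility at $p$]{Local-global compatibility at $p$ over CM fields via a root of the Hasse invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A'Campo, Hevesi, Thorne and Whitmore have shown that the $p$-adic Galois representations attached to cuspidal, regular algebraic automorphic representations of $\GL_n$ over a CM field are de Rham, with the predicted Hodge--Tate weights and semi-simplified Weil--Deligne representations. We give a short proof of their theorem. The necessary congruences are found in the cohomology of the ordinary locus of a unitary Shimura variety modulo an auxiliary prime, twisted by a root of the Hasse invariant.
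\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context}
Let $F$ be a CM field, let $\iota\colon\Qpbar\to\C$ be an isomorphism, and let $\pi$ be a cuspidal, regular algebraic automorphic representation of $\GL_n(\A_F)$. Harris--Lan--Taylor--Thorne \cite{HLTT} and Scholze \cite{Sch15} constructed a semi-simple representation $r_{\pi,\iota}\colon G_F\to\GL_n(\Qpbar)$ which corresponds to $\pi$ at almost all places. It is expected to do so at every place $v$. The state of this question is as follows.
\begin{itemize}
\item It is settled for conjugate self-dual $\pi$; see \cite{Car14} and the works cited there.
\item For $v\nmid p$ it is settled up to semi-simplification by Varma \cite{Var24}.
\item For $v\mid p$, the degree-shifting method of \cite{ACC}, developed in \cite{AC24,CN,Hev}, gave results under hypotheses on the residual representation. A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW} recently removed these hypotheses.
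\end{itemize}
The proof in \cite{AHTW}, the only one known to us, has four main parts: a quantitative torsion-vanishing theorem, deduced from the work of Fargues--Scholze and Mantovan's formula; a construction of potentially semistable pseudodeformation rings; a study of the boundary of the locally symmetric spaces of $\GL_n$, by type theory and induction on $n$; and a degree-shifting argument in $P$-ordinary Hida theory.

\subsection{Results of this paper}
We prove the main theorem of \cite{AHTW}, in the same generality, without any of these four parts.

\begin{theorem}\label{thm:main}
Let $F$, $\iota$ and $\pi$ be as above, with $n\geq1$ and $p$ arbitrary. Let $\lambda$ be the weight of $\pi$ and let $v$ be a $p$-adic place of $F$. Then:
\begin{enumerate}
\item $r_{\pi,\iota}|_{G_{F_v}}$ is de Rham, and $\HT_\tau(r_{\pi,\iota})=\{\lambda_{\iota\tau,i}+n-i : 1\leq i\leq n\}$ for each $\tau\colon F_v\to\Qpbar$.
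\item $\WD(r_{\pi,\iota}|_{G_{F_v}})^{\mathrm{ss}}\cong\iota^{-1}\rec^T_{F_v}(\pi_v)^{\mathrm{ss}}$.
\end{enumerate}
\end{theorem}

A twist of $\pi$ gives an Eisenstein system of Hecke eigenvalues for $U(n,n)$. We show that this system is a $p$-adic limit of discrete ones \emph{of the same weight and the same level at $v$}. The proof has three steps.

The first step (\S\ref{sec:ord}) replaces the Shimura variety, of dimension $d$, by its ordinary locus $Y$ modulo a prime $\ell\neq p$. An $(\ell-1)$-st root of the Hasse invariant defines a local system $\cL$ of rank one on $Y$. Locally the Hasse invariant is a product of determinants, and it follows that $\cL$ extends cleanly across the non-ordinary locus. Artin's theorem then shows that the cohomology of $\cL$ vanishes below degree $d$, even with torsion coefficients. No genericity condition intervenes.

The second step (\S\ref{sec:traces}) is local. On semistable representations with bounded weights, both the multiplicity of a Hodge--Tate weight and the trace of crystalline Frobenius can be written as $\rho\mapsto\tr\rho(b)$, for an element $b$ of the group algebra with bounded denominator. These invariants therefore respect congruences between traces.

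The third step (\S\ref{sec:boundary}) lets the level grow at the other $p$-adic places. If $F$ has enough units, a count of cohomological dimensions shows that the boundary cohomology dies in degrees $\geq d$. In the limit, the cohomology of $\cL$ is then concentrated in degree $d$, and is a quotient of interior cohomology in characteristic zero. This gives congruences for classes of every degree at once. We assemble the proof in \S\ref{sec:lgc}.

\subsection{Remarks}
No result of \cite{AHTW} is used below. That paper also proves statements about torsion classes and pseudodeformation rings, which we do not reprove. Its bound on the monodromy operator is a local consequence of Theorem \ref{thm:main} \cite[\S6]{AHTW}.

Several of our ideas are borrowed. From \cite{HLTT} come the twist by $|\det|^N$, the use of interior cohomology to detect $\pi$ in the boundary, and the use of an affine ordinary locus (there in characteristic $p$). Caraiani and Scholze \cite{CS24} apply Artin vanishing to partially compactified Igusa varieties at an auxiliary prime, and deduce from vanishing that boundary classes lift to characteristic zero. The prototype for our twist is the relation between Igusa curves and modular forms with nebentypus \cite{KM85}, and proving cleanness by a torus action is a standard device. Making room at other $p$-adic places is an idea of \cite{ACC}; for the effect of units and unipotent radicals on completed cohomology, see \cite{CE12,Hil10}. Proposition \ref{prop:limit} applies Liu's theorem to the image of a group algebra, in the manner of \cite{WWE19} and \cite{AHTW}. Proposition \ref{prop:trace} is an analogue for traces of results of Liu on congruent lattices \cite{Liu12,Liu15}, and the bound on projectors in its proof is close to the integrality of the Sen operator in \cite{GL}. We have not found Theorem \ref{thm:vanishing} or Theorem \ref{thm:congruence} in the literature.

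\subsection{Notation}
We keep the normalisations of \cite{AHTW}. Frobenius elements are geometric, and the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. For $\GL_m$ we put $\rec^T(\pi)=\rec(\pi|\det|^{(1-m)/2})$. To say that $\pi$ has weight $\lambda$ means that $\pi_\infty$ has the infinitesimal character of $V_\lambda^\vee$, where $V_\lambda$ has highest weight $\lambda$. Complex conjugation is $c$, and $\Ind$ is unnormalised induction. We write $E\subset\Qpbar$ for a sufficiently large finite extension of $\Q_p$, with ring of integers $\cO$ and uniformiser $\varpi$. Interior cohomology $H^*_!$ is the image of $H^*_c$ in $H^*$.

\section{Torsion in the cohomology of the ordinary locus}\label{sec:ord}

In this section we prove the vanishing theorem for the twisted cohomology of the ordinary locus, and check that its interior cohomology is automorphic.

\subsection{Setup}\label{subsec:setup}
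Here and in \S\ref{sec:boundary}, $F$ contains an imaginary quadratic field $F_0$ in which $p$ splits. Let $F^+$ be the maximal totally real subfield of $F$, and put $g=[F^+:\Q]$ and $d=n^2g$. Fix a place $a\mid p$ of $F$. Let $\mathfrak p$ be the place of $F_0$ below $a$, and let $\Sigma$ be the set of places of $F$ above $\mathfrak p$ other than $a$.

Let $J=\left(\begin{smallmatrix}0&\Psi\\-\Psi&0\end{smallmatrix}\right)$, where $\Psi$ is the antidiagonal $n\times n$ matrix with entries $1$. Let $\Lambda=(\mathfrak d_F^{-1})^n\oplus\cO_F^n$, a lattice which is self-dual for $\tr_{F/\Q}({}^txJy^c)$. Let $\G$ be its group of $\cO_F$-linear similitudes, with multiplier $\nu\colon\G\to\G_m$. If $q=\mathfrak q\mathfrak q^c$ splits in $F_0$, then
\begin{equation}\label{eq:split}
\G(\Q_q)=\Q_q^\times\times\prod_{v\mid\mathfrak q}\GL_{2n}(F_v),
\end{equation}
the first projection being $\nu$.

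Fix a prime $\ell\neq p$ which splits completely in $F$, and a character $\chi\colon\mathbf F_\ell^\times\to\cO^\times$ such that $\chi^2\not\equiv1\pmod\varpi$. Call an open subgroup $K=\prod_qK_q\subset\G(\widehat\Z)$ \emph{good} if it is neat, $K_\ell=\G(\Z_\ell)$, and $K_p$ is a product with respect to \eqref{eq:split}.

For good $K$, let $\fX_K$ be the PEL moduli scheme over $W(\overline{\mathbf F}_\ell)$. It is smooth of relative dimension $d$ and carries an abelian scheme $A$ of dimension $2ng$, up to prime-to-$\ell$ isogeny. Write $X_K$ for its special fibre. We identify its geometric generic fibre with the complex Shimura variety $\Sh_K$. We use the following facts from \cite[Theorems 6.4.1.1 and 7.2.4.1, \S7.2.5]{Lan13}; see also \cite[\S5]{HLTT}.
\begin{enumerate}
\item[(G1)] There is a projective minimal compactification $j\colon\fX_K\to\fX_K^*$, to which the Hodge line bundle $\omega$ extends as an ample line bundle. Changes of level and Hecke translations away from $\ell$ are finite \'etale, and extend to finite maps of the $\fX^*_K$ respecting $\omega$ and the boundary strata.
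\item[(G2)] There is a smooth projective toroidal compactification $\fX^{\mathrm{tor}}_K\to\fX^*_K$, whose boundary is a relative normal crossings divisor, and over which $A$ extends to a semi-abelian scheme. At a boundary point, the completed local ring is a power series ring over that of a moduli scheme of the same kind with smaller $n$. The boundary is cut out by a product of some of the new variables. Formally at this point, $A$ is an extension of the abelian scheme of the smaller moduli problem by a torus.
\item[(G3)] The Hasse invariant $\Ha$, the determinant of Verschiebung on invariant differentials, descends from $X_K^{\mathrm{tor}}$ to a section of $\omega^{\ell-1}$ on $X_K^*$. It is compatible with the maps in (G1).
\end{enumerate}
Let $Y_K^*\subset X_K^*$ be the locus where $\Ha\neq0$, and let $Y_K=Y_K^*\cap X_K$. Since $\omega$ is ample, $Y_K^*$ is affine. The solutions $e\in\omega$ of $e^{\ell-1}=\Ha$ form an $\mathbf F_\ell^\times$-torsor over $Y_K^*$. Its pushout by $\chi$ is a Hecke-equivariant $\cO$-local system $\cL$ of rank one.

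Let $V$ be an irreducible algebraic representation of $\G_E$, and let $\cV\subset V$ be a $\G(\Z_p)$-stable lattice. It defines a local system $\cV$ on $\fX_K$. On $Y_K$ we put
\[
\cF=\cL\otimes\cV,\qquad \cF_m=\cF/p^m,\qquad \cF_E=\cF\otimes E,\qquad \cF_\infty=\cF\otimes E/\cO,
\]
and we write $\cV_m=\cV/p^m$. The dual $\cF^\vee$ is obtained in the same way from $\chi^{-1}$ and $\cV^\vee$.

Consider the Hecke algebra over $E$ of level $K$ away from $\ell$ and $\Sigma$. Let $\cH$ be the $\cO$-subalgebra of functions $f$ such that $f(h)h_p\cV\subset\cV$ for all $h$. Every function has a multiple by a power of $p$ in $\cH$. The algebra $\cH$ acts by correspondences on the cohomology, with or without compact support, of all the sheaves above. The action commutes with changes of level at $\Sigma$, and with $K_\Sigma=\prod_{v\in\Sigma}K_v$.

\subsection{The statement}

\begin{theorem}\label{thm:vanishing}
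Let $K$ be good and $m\geq1$. Then the natural map
\[
R\Gamma_c(Y_K,\cF_m)\to R\Gamma(Y_K^*,j_!\cF_m)
\]
is an isomorphism. Moreover $H^i_c(Y_K,\cF_m)=0$ for $i>d$, and $H^i(Y_K,\cF_m)=0$ for $i<d$.
\end{theorem}

\subsection{The proof}

\begin{lemma}\label{lem:coordinates}
Let $y$ be a closed point of $X_K^{\mathrm{tor}}$ at which $\Ha$ vanishes. There are \'etale coordinates centred at $y$ in which the boundary is a union of coordinate hyperplanes and $\Ha$ is a unit times $f^2$, where $f$ is a polynomial which is homogeneous of degree one in some subset of the variables.
\end{lemma}

\begin{proof}
By Artin approximation \cite{Art69} it is enough to find formal coordinates. Verschiebung is an isomorphism on a torus, so (G2) reduces us, after changing $n$, to the case $y\in X_K$.

Let $\cD=H^1_{\dR}(A/X_K)$, let $\cW\subset\cD$ be the Hodge bundle, and let $\cN$ be the kernel of the surjection $\cD\to\cW^{(\ell)}$ given by Verschiebung. Then $\cN$ is stable under the Gauss--Manin connection $\nabla$. The three bundles decompose over the places $\fl\mid\ell$ of $F$, with summands of ranks $2n$, $n$ and $n$, and
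\[
\Ha=\prod_{\fl\mid\ell}f_\fl,\qquad f_\fl=\det(\cW_\fl\to\cD_\fl/\cN_\fl).
\]
The polarisation puts $\cD_\fl$ and $\cD_{\fl^c}$ in perfect duality, and $\cW$ and $\cN$ are Lagrangian. The map defining $f_{\fl^c}$ is therefore dual to $\cN_\fl\to\cD_\fl/\cW_\fl$. So $f_\fl$ and $f_{\fl^c}$ are both unit multiples of $\det(\cW_\fl\oplus\cN_\fl\to\cD_\fl)$. From now on let $\fl$ run over one place in each conjugate pair, and put $f=\prod_\fl f_\fl$.

Choose a basis of the fibre $\cD_{\fl,y}$ containing bases of both $\cW_{\fl,y}$ and $\cN_{\fl,y}$. Extend each basis vector to a local section $s$ with $(\nabla s)(y)=0$, taking $s$ in $\cN_\fl$ if the vector lies in $\cN_{\fl,y}$. In this basis $\cW_\fl$ is the graph of an $n\times n$ matrix $t_\fl$ of functions vanishing at $y$. The differential of $(t_\fl)_\fl$ at $y$ is the Kodaira--Spencer isomorphism, so the entries of the $t_\fl$ are coordinates at $y$. Up to sign, $f_\fl$ is a minor of $t_\fl$ of size $\dim(\cW_{\fl,y}\cap\cN_{\fl,y})$. As $\Ha(y)=0$, one of these minors has positive size, and $f$ is homogeneous of degree one in the variables of its first row.
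\end{proof}

\begin{lemma}\label{lem:clean}
Let $k\colon Y_K\to X_K^*$ be the inclusion. Then $Rk_*\cF_m$ vanishes outside $Y_K^*$.
\end{lemma}

\begin{proof}
Choose a good normal subgroup $K'\subset K$ acting trivially on $\cV_m$. The complex $Rk_*\cF_m$ is obtained from its analogue at level $K'$ by pushing forward along the finite map $X^*_{K'}\to X^*_K$ and applying $R\Gamma(K/K',-)$. We may therefore assume that $\cF_m=\cL/p^m$. By proper base change, it is enough to show that the derived direct image of $\cL/p^m$ under $Y_K\to X_K^{\mathrm{tor}}$ vanishes at each point $y$ as in Lemma \ref{lem:coordinates}.

Let $\cK$ be the Kummer sheaf of $\cO/p^m$-modules on $\G_m$ attached to $\chi^2$. Units have $(\ell-1)$-st roots \'etale locally, so the stalk in question is the stalk at $0$ of $Ro_*f^*\cK$. Here $o$ is the inclusion in affine $d$-space of the complement of $\{f=0\}$ and of some coordinate hyperplanes. Let $\G_m$ act by scaling the variables in which $f$ has degree one. The action map $\alpha$ is smooth, preserves this open set, and satisfies $f(\alpha(s,t))=sf(t)$. Smooth base change gives
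\[
\alpha^*R^qo_*f^*\cK\cong\cK\boxtimes R^qo_*f^*\cK .
\]
Let $M$ be the stalk of $R^qo_*f^*\cK$ at $0$. Restricting to $\G_m\times\{0\}$, we see that $\cK\otimes M$ is constant. Some value of $\chi^2-1$ is a unit in $\cO$, so $M=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
Since $X_K^*$ is proper, Lemma \ref{lem:clean} for $\cF^\vee$ shows that
\[
R\Gamma_c(Y_K^*,Rj_*\cF_m^\vee)\to R\Gamma(Y_K^*,Rj_*\cF_m^\vee)
\]
is an isomorphism. The first assertion is the Verdier dual of this. The vanishing of $H^i_c$ follows from Artin's theorem, as $Y_K^*$ is affine of dimension $d$. Poincar\'e duality then gives the vanishing of $H^i$.
\end{proof}

\subsection{Rational middle degree cohomology}
Call an automorphic representation $\Pi$ of $\G(\A)$ \emph{$V$-cohomological} if $\Pi_\infty\otimes(V\otimes_{E,\iota}\C)$ has non-zero $(\mathfrak g,K_\infty)$-cohomology.

\begin{prop}\label{prop:automorphic}
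The $\cH$-module $H^d_!(Y_K,\cF_E)\otimes_{E,\iota}\C$ is a subquotient of a finite direct sum of modules $(\Pi^{\infty,\ell})^{K^\ell}$, with $\Pi$ discrete and $V$-cohomological.
\end{prop}

\begin{proof}
Let $\mathfrak I\to\fX_K$ classify closed embeddings of group schemes $\mu_\ell^{2ng}\to A[\ell]$. By Cartier duality it is open in a scheme of homomorphisms from a finite flat group scheme to a constant one, so it is \'etale, separated and of finite type over $\fX_K$. Its geometric generic fibre $I_\C$ is a finite disjoint union of Shimura varieties $\Sh_{K^\ell K'_\ell}$. Its special fibre $I$ is a $\GL_{2ng}(\mathbf F_\ell)$-torsor over $Y_K$. On $I$ the section $e=\bigwedge_i dt_i/t_i$ of $\omega$ satisfies $e^{\ell-1}=\Ha$. Hence $H^d_!(Y_K,\cF_E)$ is a direct summand of $H^d_!(I,V)$.

As $\mathfrak I$ is smooth, its nearby cycles are $R\Psi\cV_m=\cV_m$. The specialisation maps \cite[XIII, \S2.1]{SGA7} thus give an $\cH$-equivariant factorisation
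\[
H^d_c(I,V)\to H^d_c(I_\C,V)\to H^d(I_\C,V)\to H^d(I,V)
\]
of the map forgetting supports. So $H^d_!(I,V)$ is a subquotient of $H^d_!(I_\C,V)$. The interior cohomology of a Shimura variety is a subquotient of its $L^2$-cohomology, which is finite-dimensional and equal to the $(\mathfrak g,K_\infty)$-cohomology of the discrete spectrum \cite{BC83}.
\end{proof}

\section{Traces of semistable representations}\label{sec:traces}

This section shows that the invariants in Theorem \ref{thm:main} can be read off from congruences between traces. Fix a finite extension $L/\Q_p$, all of whose embeddings in $\Qpbar$ land in $E$, and a bounded interval $\mathcal I\subset\Z$. Call a representation of $G_L$ \emph{$\mathcal I$-semistable} if it is semistable with Hodge--Tate weights in $\mathcal I$. In the proofs we may twist by a power of $\epsilon$, and so we assume that $\mathcal I=[0,h]$.

\subsection{Recollection on integral $p$-adic Hodge theory}
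Let $\mathcal C$ be the category of $G_L$-stable $\Z_p$-lattices in $\mathcal I$-semistable $\Q_p$-representations.

\begin{theorem}[Liu \cite{Liu07}]\label{thm:liu}
Let $T$ be a finite free $\Z_p$-representation of $G_L$. If $T/p^m$ is a quotient of an object of $\mathcal C$ for every $m$, then $T\in\mathcal C$.
\end{theorem}

Let $k_L$ be the residue field of $L$, of order $p^f$, and let $\varpi_L$ be a uniformiser. Put $u=[\varpi_L^\flat]\in\Ainf$ and $\mathfrak S=W(k_L)[[u]]$. Put $\ft=[\varepsilon^{1/p}]-1$, where $\varepsilon=(1,\zeta_p,\dots)$. Then $\theta(\ft)=\zeta_p-1$, and $\varphi(\ft)/\ft$ is a unit times the Eisenstein polynomial of $\varpi_L$ evaluated at $u$. The element $\xi=u-\varpi_L$ is a uniformiser of $B_\dR^+$, so $L((\xi))\subset B_\dR$.

The theory of Breuil--Kisin modules \cite{Kis06} attaches to $T\in\mathcal C$, functorially, a $\varphi$-stable finite free $\mathfrak S$-submodule $\fM\subset T\otimes\Ainf$ with the following properties.
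\begin{enumerate}
\item[(K1)] The map $\fM\otimes_{\mathfrak S}\Ainf\to T\otimes\Ainf$ is injective, and $\ft^h$ kills its cokernel.
\item[(K2)] There is a natural isomorphism of $\varphi$-modules $(\fM/u)[1/p]\cong D_{\mathrm{st}}(T[1/p])$.
\item[(K3)] Inside $T\otimes B_\dR$ we have $\fM\subset D_\dR(T[1/p])\otimes_LL((\xi))$.
\end{enumerate}
See \cite[\S2.1, \S2.3, and the proof of Lemma 3.1.1]{Liu18}, where our $T$ is denoted $T^\vee$ and the embedding is twisted by $\varphi$. For (K3), it is recalled there that bases of $\varphi^*\fM$ and of $D_{\mathrm{st}}$ differ by an invertible matrix over $S[1/p][\log u]$, with $S$ Breuil's divided power ring. This ring lies in $L[[\xi]]$, and $\varphi^*\fM$ and $\fM$ agree after inverting the Eisenstein polynomial.

\subsection{Hodge--Tate weights and Frobenius as traces}

\begin{prop}\label{prop:trace}
Let $\phi$ be one of the following functions of an $\mathcal I$-semistable $\Qpbar$-representation $\rho$ of $G_L$:
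\begin{enumerate}
\item the trace of $\Frob_L$ on $\WD(\rho)$;
\item the multiplicity of $i$ in $\HT_\tau(\rho)$, for fixed $i$ and $\tau\colon L\to E$.
\end{enumerate}
There is an integer $C\geq0$ such that, for any finite set of such representations, some $b\in\cO[G_L]$ satisfies $\tr\rho(b)=p^C\phi(\rho)$ for all $\rho$ in the set.
\end{prop}

\begin{proof}
Let $R$ be a $p$-adically complete, $p$-torsion-free ring, and suppose given $R$-linear endomorphisms $\alpha_T$ of $T\otimes R$, natural in $T\in\mathcal C$. Then each $\alpha_T$ is the action of an element of $R[G_L]$. Indeed, the image $B$ of $\Z_p[G_L]$ in $\End(T)$ is an object of $\mathcal C$ under left multiplication. Naturality for the maps $B\to T$, $b\mapsto bt$, shows that $\alpha_T$ is multiplication by $\alpha_B(1)\in B\otimes R$.

Realise the given representations over a finite extension $E'/E$, and take for $T$ the direct sum of lattices in them. We obtain an element $\sum_\sigma r_\sigma\sigma\in R[G_L]$ such that, for each given $\rho$, the trace of $\alpha$ on $\rho\otimes R$ is
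\[
\sum_\sigma\tr\rho(\sigma)\otimes r_\sigma\in E'\otimes_{\Z_p}R .
\]
It is therefore enough to find $R$, $\alpha$ and a continuous $\Q_p$-linear map $\kappa\colon R[1/p]\to E$, independent of the finite set, such that $y\otimes r\mapsto y\kappa(r)$ sends this trace to $\phi(\rho)$. For then $p^C\kappa(R)\subset\cO$ for some $C$, and we take $b=\sum p^C\kappa(r_\sigma)\sigma$.

(1) Let $R=\Ainf/u$, which is $p$-adically complete and $p$-torsion-free. We claim that $\ft^h\neq0$ in $R$. If not, write $\ft^h=u^ky$ with $k\geq1$ maximal; this is possible as $\ft\not\equiv0\pmod p$. Applying $\varphi$ gives $(\varphi(\ft)/\ft)^hy=u^{(p-1)k}\varphi(y)$. Thus $p^hy=0$ in $R$, so $u$ divides $y$, a contradiction. By the Hahn--Banach theorem we can choose $\kappa$ with $\kappa(\ft^h)=1$.

By (K1) there are natural maps between $T\otimes R$ and $(\fM/u)\otimes_{W(k_L)}R$, in both directions, whose composites are $\ft^h$. Let $\alpha_T$ be
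\[
T\otimes R\longrightarrow(\fM/u)\otimes_{W(k_L)}R\xrightarrow{\ \varphi^f\otimes1\ }(\fM/u)\otimes_{W(k_L)}R\longrightarrow T\otimes R .
\]
By (K2) and the definition of $\WD(\rho)$, its trace on $\rho\otimes R$ is $\phi(\rho)\otimes\ft^h$, as required.

(2) Let $R=\cO_{\C_p}$, and let $P_i$ be the projector onto the part of weight $i$ in the Hodge--Tate decomposition of $T\otimes\C_p$. Its trace on $\rho\otimes\C_p$ is the element of $E'\otimes_{\Q_p}L=\prod_\tau E'$ whose $\tau$-component is the multiplicity of $i$ in $\HT_\tau(\rho)$. We show that $p^{C'}P_i$ preserves $T\otimes R$, with $C'$ independent of $T$. We can then take $\alpha=p^{C'}P_i$, and for $\kappa$ any continuous extension of $p^{-C'}\tau$.

Choose a basis $(d_k)$ of $D_\dR(T[1/p])$ adapted to the filtration, with $d_k$ in degree $i_k$. The elements $\xi^{-i_k}d_k$ form a basis of $T\otimes B_\dR^+$. Their images $e_k$ under $\theta$ form a basis of $T\otimes\C_p$, with $e_k$ of weight $i_k$. By (K3), $\theta(\fM)\subset\sum_kLe_k$. For $\sigma\in G_L$ and $y\in\theta(\fM)$ we deduce that
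\[
\sum_{i=0}^hs_\sigma^iP_i(y)=\sigma(y)\in T\otimes R,\qquad\text{where }s_\sigma=\theta(\xi/\sigma\xi).
\]
Write $\sigma u=u[\varepsilon]^{n(\sigma)}$ with $n(\sigma)\in\Z_p$. Then $s_\sigma^{-1}=1+n(\sigma)\varpi_L\,\theta(([\varepsilon]-1)/\xi)$, and this takes infinitely many values. Fix $h+1$ elements $\sigma$ with distinct $s_\sigma$. Inverting a Vandermonde matrix bounds the denominator of $P_i(y)$ independently of $T$ and $y$. By (K1), the $R$-span of $\theta(\fM)$ contains $(\zeta_p-1)^h(T\otimes R)$, so the denominator of $P_i$ is bounded too.
\end{proof}

\subsection{Limits of semistable representations}
Suppose now that $L$ is an extension of a completion of the number field $F$, so that $G_L\subset G_F$.

\begin{prop}\label{prop:limit}
Let $\rho$ be a continuous semi-simple representation of $G_F$ over $E$. Suppose that for each $m$ there are finitely many continuous $\Qpbar$-representations $\rho_j$ of $G_F$, each $\mathcal I$-semistable on $G_L$, such that for $b\in\cO[G_F]$,
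\[
\tr\rho_j(b)=0\text{ for all }j\quad\Longrightarrow\quad\tr\rho(b)\in p^m\cO .
\]
Then $\rho|_{G_L}$ is $\mathcal I$-semistable.
\end{prop}

\begin{proof}
Let $B=\rho(\cO[G_F])$. As $\rho$ is semi-simple, its trace form on $B[1/p]$ is non-degenerate, so the dual lattice of $B$ lies in $p^{-C}B$ for some $C$. Let $B_m$ be the image of $\cO[G_F]$ in $\prod_j\End(\rho_j)$, which is an object of $\mathcal C$ under left multiplication. If $b$ maps to $0$ in $B_m$, then $\tr\rho(bb')\in p^m\cO$ for all $b'\in\cO[G_F]$, and hence $\rho(b)\in p^{m-C}B$. So $B/p^{m-C}$ is a quotient of $B_m$ for $m\geq C$. Theorem \ref{thm:liu} gives $B\in\mathcal C$, and $\rho$ is a quotient of a sum of copies of $B[1/p]$.
\end{proof}

\section{Boundary cohomology and congruences}\label{sec:boundary}

We return to the setting of \S\ref{subsec:setup}. We show that every system of Hecke eigenvalues in the boundary cohomology of $\cF_E$ is a limit of interior ones, and that a twist of $\pi$ supplies such a system.

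\subsection{Generalities on the boundary}\label{subsec:generalities}
Nearby cycles allow us to do all boundary computations over $\C$. For a constructible complex $\cG$ of $\cO/p^m$-modules on $\Sh_K^*$, put
\[
\Phi(\cG)=R\Gamma(Y_K^*,\cL\otimes R\Psi\cG).
\]
This functor is compatible with direct image along the finite maps of (G1). If $\cG$ is a sheaf with support of dimension $\leq s$, then $R^q\Psi\cG$ has support of dimension $\leq s-q$ \cite[\S4.4]{BBD}. Artin's theorem on $Y_K^*$ therefore gives
\begin{equation}\label{eq:artin}
H^i(\Phi(\cG))=0\qquad\text{for }i>s .
\end{equation}

We have $R\Psi j_!\cV_m=j_!\cV_m$ and $R\Psi Rj_*\cV_m=Rj_*\cV_m$. Indeed, $\cV_m$ is tamely ramified along the boundary of $\fX_K^{\mathrm{tor}}$, whose generic points have characteristic zero. So the first equality holds on $\fX^{\mathrm{tor}}_K$ by \cite[XIII, 2.1.11]{SGA7}, the second follows by duality \cite[\S4]{Ill94}, and both are preserved by proper direct image.

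Let $\cB$ be the restriction of $Rj_*\cV_m$ to the boundary of $\Sh_K^*$, and put $H^i_\partial(Y_K,\cF_m)=H^i(\Phi(\cB))$. Apply $\Phi$ to the triangle $j_!\cV_m\to Rj_*\cV_m\to\cB$. By Theorem \ref{thm:vanishing}, we get an $\cH$-equivariant exact sequence
\begin{equation}\label{eq:les}
\cdots\to H^i_c(Y_K,\cF_m)\to H^i(Y_K,\cF_m)\to H^i_\partial(Y_K,\cF_m)\to H^{i+1}_c(Y_K,\cF_m)\to\cdots .
\end{equation}
The groups are finite, so limits over $m$ give the same sequence for $\cF_E$ and for $\cF_\infty$.

We recall the topology of $\Sh^*_K$; see \cite{Zuc83,Pin92}. Its boundary has strata indexed by $1\leq k\leq n$, of dimension $(n-k)^2g$. Let $W_k\subset F^{2n}$ be the span of the first $k$ basis vectors. Let $Q_k\subset\ker\nu$ be the subgroup which preserves $W_k$ and acts trivially on $W_k^\perp/W_k$. Then $Q_k=\Res_{F/\Q}\GL_k\ltimes U_k$, where $U_k$ is an extension of an $F^+$-vector group of dimension $4k(n-k)$ by one of dimension $k^2$. The identity of $\Sh_K(\C)$ extends to a continuous map $\beta$ from the Borel--Serre compactification to $\Sh_K^*(\C)$, and $Rj_*\cV_m=R\beta_*\cV_m$. At a point of the $k$-th stratum with adelic coordinate $h\in\G(\A^\infty)$, this identifies the stalk of $\cB$ with
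\begin{equation}\label{eq:stalk}
R\Gamma(Q_k(\Q)\cap hKh^{-1},\cV_m).
\end{equation}
Shrinking $K$ corresponds to restriction in group cohomology.

\subsection{Vanishing in a tower}
For $r\geq0$, let $K(r)\subset K$ be the subgroup of elements congruent to $1$ modulo $p^r$ at the places of $\Sigma$. The level at $a$ does not change. In this subsection and the next we make the following assumption.

\begin{assumption}\label{ass:units}
The image of $\log\colon\cO_F^\times\otimes\Z_p\to\prod_{v\in\Sigma}F_v$ has $\Z_p$-rank at least $2n^2\delta$, where $\delta=[F_a:\Q_p]$.
\end{assumption}

\begin{lemma}\label{lem:cd}
Let $\Gamma_r=Q_k(\Q)\cap hK(r)h^{-1}$. Then $\varinjlim_rH^q(\Gamma_r,\cV_m)=0$ for $q\geq k^2g$.
\end{lemma}

\begin{proof}
For a decreasing sequence of groups $G_r$, write $\cd G_\bullet\leq e$ if $\varinjlim_rH^q(G_r,M)=0$ whenever $q>e$ and $M$ is a finite $p$-primary module for some $G_r$. By the Hochschild--Serre spectral sequence, these bounds add in extensions whose kernels are polycyclic (and so have finite cohomology).

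Filter $\Gamma_r$ by the two steps of $U_k$, and by the subgroup of elements whose image in $\GL_k(F)$ is scalar. By neatness, the top quotient is a torsion-free discrete subgroup of $\mathrm{PGL}_k(\C)^g$. It acts freely on a symmetric space of dimension $(k^2-1)g$, which bounds its cohomological dimension.

The other three graded pieces are sequences $A_\bullet$ of free abelian groups of finite rank, each of finite index in the preceding one. For these, $\varinjlim_rH^q(A_r,M)$ is the continuous cohomology of $\bigcap_r\widehat A_r$. So $\cd A_\bullet$ is at most the $\Z_p$-rank of $A_\infty=\bigcap_r(A_r\otimes\Z_p)$. Now the elements of $\Gamma_r$ tend uniformly to $1$ at the places of $\Sigma$, and $\Sigma\cup\{a\}$ is in bijection with the $p$-adic places of $F^+$. For a unipotent piece, lying in an $F^+$-vector space $U$, it follows that $A_\infty\subset U\otimes_{F^+}F_a$. These two pieces contribute at most $(k^2+4k(n-k))\delta\leq2n^2\delta$. The scalar piece lies in $\cO_F^\times$, which has rank $g-1$, and its $A_\infty$ is killed by the map of Assumption \ref{ass:units}. It contributes at most $g-1-2n^2\delta$. In total,
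\[
\cd\Gamma_\bullet\leq(k^2-1)g+2n^2\delta+(g-1-2n^2\delta)=k^2g-1.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:boundary}
We have $\varinjlim_rH^i_\partial(Y_{K(r)},\cF_m)=0$ for $i\geq d$.
\end{prop}

\begin{proof}
Let $\cB^q_r$ be the $q$-th cohomology sheaf of $\cB$ at level $K(r)$. Fix $r$ and $q$. For $r'\geq r$, consider the map from $\cB^q_r$ to the direct image of $\cB^q_{r'}$. Its kernel increases with $r'$, and stabilises because $\cB^q_r$ is constructible. By \eqref{eq:stalk} and Lemma \ref{lem:cd}, its image is then supported on the strata with $k^2g>q$. These have dimension
\[
(n-k)^2g\leq d-k^2g<d-q .
\]
By \eqref{eq:artin}, the map $H^s(\Phi(\cB^q_r))\to H^s(\Phi(\cB^q_{r'}))$ is zero for $s+q\geq d$ and $r'$ large. Now pass to the limit in the spectral sequences $H^s(\Phi(\cB^q_r))\Rightarrow H^{s+q}_\partial(Y_{K(r)},\cF_m)$.
\end{proof}

\subsection{Congruences with interior cohomology}
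Let $\T\subset\cH$ be a commutative $\cO$-subalgebra, and let $I_r\subset\T$ be the annihilator of $H^d_!(Y_{K(r)},\cF_E)$. The ideals $I_r$ decrease with $r$, and each $\T/I_r$ is a finite free $\cO$-module.

\begin{theorem}\label{thm:congruence}
Suppose that Assumption \ref{ass:units} holds, and let $x\colon\T\to\cO$ be a system of eigenvalues occurring in $H^*_\partial(Y_K,\cF_E)$. Then for every $m$ there is an $r$ such that $x(I_r)\subset p^m\cO$.
\end{theorem}

\begin{proof}
By \eqref{eq:les}, $x$ occurs in $H^*(Y_K,\cF_E)$ or in $H^*_c(Y_K,\cF_E)$. In the second case, replace $\cF$ by $\cF^\vee$ and each operator by its transpose. By Poincar\'e duality this leaves the $I_r$ unchanged and puts us in the first case.

Put $\widetilde H^i=\varinjlim_rH^i(Y_{K(r)},\cF_\infty)$, and define $\widetilde H^i_c$ likewise. Theorem \ref{thm:vanishing}, Proposition \ref{prop:boundary} and \eqref{eq:les} show that $\widetilde H^i=0$ for $i\neq d$, and that $\widetilde H^d_c\to\widetilde H^d$ is surjective. The map $H^d_c(Y_{K(r)},\cF_E)\to H^d_c(Y_{K(r)},\cF_\infty)$ is also surjective, since $H_c^{d+1}(Y_{K(r)},\cF)=0$. Hence $\widetilde H^d$ is the union of the images of the groups $H^d_!(Y_{K(r)},\cF_E)$. In particular, each of its elements is killed by some $I_r$.

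The Hochschild--Serre spectral sequence gives $\T$-equivariant isomorphisms
\[
H^{d+i}(Y_K,\cF_\infty)\cong H^i(K_\Sigma,\widetilde H^d).
\]
A continuous cochain with values in the discrete module $\widetilde H^d$ takes finitely many values. So each element of $H^*(Y_K,\cF_\infty)$ is also killed by some $I_r$.

Finally, take an $E$-line in $H^*(Y_K,\cF_E)$ on which $\T$ acts by $x$. Its image in $H^*(Y_K,\cF_\infty)$ is isomorphic to $E/\cO$. Choose $r$ so that $I_r$ kills the element $p^{-m}$ of this image.
\end{proof}

\subsection{Eisenstein classes}\label{subsec:eisenstein}
Let $P=M\ltimes U_n\subset\G$ be the stabiliser of $W_n$. We identify $M$ with $\G_m\times\Res_{F/\Q}\GL_n$ using $\nu$ and the lower right block. Given a weight $\lambda$ for $\GL_n$, and $\tau\colon F\to E$ inducing $\mathfrak p$, put
\[
\widetilde\lambda_\tau=(-\lambda_{\iota\tau c,n},\dots,-\lambda_{\iota\tau c,1},\lambda_{\iota\tau,1},\dots,\lambda_{\iota\tau,n}).
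\]
If these are all dominant, let $V_{\widetilde\lambda}$ be the representation of $\G_E=\G_m\times\prod_\tau\GL_{2n}$ which has highest weight $(\widetilde\lambda_\tau)$ and is trivial on $\G_m$. As a representation of $M$, its $U_n$-invariants are $V_\lambda$ twisted by a power of $\nu$.

\begin{prop}\label{prop:eisenstein}
There is a finite order Hecke character $\eta$ of $F$, unramified outside $\ell$, with the following property. Let $\pi$ be cuspidal, regular algebraic of weight $\lambda$, and unramified above $\ell$. Suppose that $\widetilde\lambda$ is dominant and $V=V_{\widetilde\lambda}$. Then, for some unramified character $\mu$ and all good $K$, the $\cH$-module
\begin{equation}\label{eq:induced}
\Bigl(\Ind_{P(\A^{\infty,\ell})}^{\G(\A^{\infty,\ell})}\mu\otimes(\pi\otimes\eta)^{\infty,\ell}\Bigr)^{K^\ell}
\end{equation}
is a subquotient of $H^*_\partial(Y_K,\cF_E)\otimes_{E,\iota}\C$.
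\end{prop}

\begin{proof}
Let $\Gamma\subset P(\Z_{(\ell)})$ be the subgroup where $\nu>0$, and let $X^P$ be the Borel--Serre face of $P$. The Siegel stratum
\[
S_K=\Gamma\backslash\bigl(X^P\times\G(\A^{\infty,\ell})/K^\ell\bigr)
\]
is open in the Borel--Serre boundary; call the inclusion $o$. The map $\beta$ sends $S_K$ onto the finite set $Z_K=\Gamma\backslash\G(\A^{\infty,\ell})/K^\ell$ of zero-dimensional cusps.

These cusps specialise to points of $Y_K^*$, and we first describe $\cL$ there. Above the cusp with coordinate $h$, the semi-abelian scheme is a split torus whose cocharacter group, tensored with $\Z_{(\ell)}$, is $(W_n\cap\Lambda)\otimes\Z_{(\ell)}$. This identification is compatible with Hecke translation, and changes by $\gamma\in\Gamma$ when $h$ is replaced by $\gamma h$ (see \cite{Lan12} for the comparison of algebraic and analytic cusps). A basis of this module gives a generator $e=\bigwedge_idt_i/t_i$ of $\omega$ with $e^{\ell-1}=\Ha$. Thus $\cL$ on $Z_K$ is the equivariant local system attached to the character $\chi^{\pm1}\circ\Delta$ of $\Gamma$, where $\Delta\colon P\to\G_m$ is the determinant of $W_n$ over $\Q$. The sign is immaterial. We use the same letter $\cL$ for the pull-back to $S_K$.

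In the Hecke-equivariant sequence $R\beta_*o_!\cV_m\to\cB\to R\beta_*Ro_*\cV_m$, the outer terms are supported on $Z_K$. Applying $\Phi$ and passing to the limit, we obtain maps
\[
H^*_c(S_K,\cL\otimes V)\to H^*_\partial(Y_K,\cF_E)\to H^*(S_K,\cL\otimes V)
\]
whose composite forgets supports. So it is enough to find \eqref{eq:induced} in $H^*_!(S_K,\cL\otimes V)\otimes\C$.

The character $\Delta$ is positive on $\Gamma$, being a norm from $F$. By the product formula, $\chi\circ\Delta$ therefore extends from $\Gamma$ to the smooth character $\psi=\chi(|\Delta(\cdot)|^{-1})$ of $P(\A^{\infty,\ell})$. The function $\psi^{\pm1}$ trivialises $\cL$ on the spaces $\Gamma\backslash(X^P\times P(\A^{\infty,\ell})/K_P)$. Let $H_P$ be the direct limit over $K_P$ of their interior cohomology with coefficients in $V$. Decomposing $S_K$ according to $P(\A^{\infty,\ell})\backslash\G(\A^{\infty,\ell})/K^\ell$ gives
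\[
H^*_!(S_K,\cL\otimes V)=\Bigl(\Ind_{P(\A^{\infty,\ell})}^{\G(\A^{\infty,\ell})}H_P\otimes\psi^{\pm1}\Bigr)^{K^\ell}.
\]
On $\GL_n(\A_F^{\infty,\ell})$ this last character is $\eta\circ\det$, where $\eta$ is the Dirichlet character $\chi$ or $\chi^{-1}$ composed with $N_{F/\Q}$.

It remains to find $\mu\otimes\pi^{\infty,\ell}$ in $H_P\otimes\C$. For $K_P=K_M\ltimes K_U$, the space for $P$ is a bundle of compact tori over the space for $M$, with a section induced by $M\subset P$. Pull-back and the inclusion $V^{U_n}\subset V$ map the interior cohomology of $V^{U_n}$ on the spaces for $M$ to $H_P$, equivariantly for $P(\A^{\infty,\ell})$. This map is injective, because the section and the $M$-equivariant projection $V\to V^{U_n}$ give a left inverse. Finally $\pi^\infty$ occurs in the cuspidal cohomology of $V_\lambda$ \cite[Lemme 3.14]{Clo90}, and cuspidal cohomology injects into interior cohomology \cite{Bor81}. The factor $\G_m$ contributes a power $\mu$ of $|\cdot|$.
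\end{proof}

\section{Local-global compatibility}\label{sec:lgc}

We now combine the congruences of \S\ref{sec:boundary} with the results of \S\ref{sec:traces}, starting from the conjugate self-dual case.

\subsection{Galois representations for the unitary group}
The following theorem is the combination of Shin's base change for discrete representations \cite{Shi14}, the description of the discrete spectrum of general linear groups \cite{MW89}, and local-global compatibility for conjugate self-dual cuspidal representations \cite{Car14}. Compare \cite[Theorem 1.2, Corollary 1.3]{HLTT} and \cite[Theorem 2.3.3]{ACC}.

\begin{theorem}\label{thm:selfdual}
Let $\Pi$ be a discrete, $V_{\widetilde\lambda}$-cohomological automorphic representation of $\G(\A)$. There is a continuous representation $\rho_\Pi\colon G_F\to\GL_{2n}(\Qpbar)$, unramified almost everywhere, such that:
\begin{enumerate}
\item $\rho_\Pi$ is de Rham at $p$, and $\HT_\tau(\rho_\Pi)=\{\widetilde\lambda_{\tau,i}+2n-i:1\leq i\leq2n\}$ for $\tau$ inducing $\mathfrak p$;
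\item $\WD(\rho_\Pi|_{G_{F_v}})^{\mathrm{ss}}\cong\iota^{-1}\rec^T_{F_v}(\Pi_v)^{\mathrm{ss}}$ whenever the residue characteristic of $v$ splits in $F_0$. Here $\Pi_v$ is defined using \eqref{eq:split}.
\end{enumerate}
\end{theorem}

\subsection{Enlarging the field}

\begin{lemma}\label{lem:basechange}
It suffices to prove Theorem \ref{thm:main} when $F$ and $a=v$ are as in \S\ref{subsec:setup} and satisfy Assumption \ref{ass:units}.
\end{lemma}

\begin{proof}
Choose $s$ with $2^s>2n^2[F_v:\Q_p]$. Adjoin to $F$, one at a time, an imaginary quadratic field $F_0$ and $s$ real quadratic fields. We take each to be split at $p$, and ramified at some prime where $F$, $\pi$ and the earlier fields are unramified. At each step the representation is not isomorphic to its twist by the quadratic character, so its base change is cuspidal \cite[Ch.~3, Theorems 4.2 and 5.1]{AC89}. Let $F'$ be the resulting CM field, and let $a$ be a place above $v$. Then $F'_a=F_v$, and base change preserves the weight and the local component at $v$, and restricts $r_{\pi,\iota}$ to $G_{F'}$. So the theorem for $(F',a)$ implies the theorem for $(F,v)$.

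Let $F_1$ be the compositum of the real quadratic fields, and embed it in $\Q_p$. For a non-trivial character $\psi$ of $\mathrm{Gal}(F_1/\Q)$, let $y_\psi$ be a fundamental unit of the corresponding quadratic field. The vector $(\log\sigma y_\psi)_\sigma$ is a non-zero multiple of $(\psi(\sigma))_\sigma$. These $2^s-1$ vectors form a basis of the hyperplane of sum zero, so they remain independent when one coordinate is deleted. Every $p$-adic place of $F_1$, except perhaps the one below $a$, lies below a place of $\Sigma$. Assumption \ref{ass:units} follows.
\end{proof}

\subsection{Finishing the proof of Theorem \ref{thm:main}}

\begin{proof}
We place ourselves in the situation of Lemma \ref{lem:basechange}. Choose a prime $\ell\neq p$ which splits completely in $F(\mu_{15})$, and above which $\pi$ is unramified. Choose $\chi$ of order $3$ or $5$, different from $p$. Let $\eta$ be as in Proposition \ref{prop:eisenstein}. It is enough to prove the theorem for $\pi'=\pi\otimes\eta$. Put
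\begin{align*}
\rho_1&=r_{\pi',\iota}, & \rho_2&=\rho_1^{c,\vee}\epsilon^{1-2n},\\
\sigma_{1,v}&=\iota^{-1}\rec^T_{F_v}(\pi'_v)^{\mathrm{ss}}, & \sigma_{2,v}&=\sigma_{1,v^c}^{c,\vee}|\cdot|^{1-2n}.
\end{align*}
The representation $\pi\otimes|\det|^N$ has weight $\lambda-N$. Fix an integer $N$ so large that the weight $\widetilde\lambda$ attached to $\lambda-N$ in \S\ref{subsec:eisenstein} is dominant. Put $V=V_{\widetilde\lambda}$ and
\[
\rho=\rho_1\epsilon^N\oplus\rho_2\epsilon^{-N},\qquad \sigma_v=\sigma_{1,v}|\cdot|^N\oplus\sigma_{2,v}|\cdot|^{-N}.
\]
Choose a good $K$ such that the module \eqref{eq:induced}, formed from $\pi\otimes|\det|^N$, is non-zero. At a place $v\nmid\ell$ whose residue characteristic splits in $F_0$, the local factor of the induced representation is
\[
\Ind\bigl((\pi'_{v^c})^{c,\vee}|\det|^{-N}\otimes\pi'_v|\det|^N\bigr).
\]
All its irreducible subquotients have semi-simplified Tate-normalised parameter $\iota\sigma_v$.

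\emph{Step 1: the field $L$ and the Hecke algebra.} Fix $w\in W_{F_a}$ lifting a positive power of Frobenius. The irreducible representations $\Pi_a$ of $\GL_{2n}(F_a)$ with $\Pi_a^{K_a}\neq0$ lie in finitely many Bernstein components. So there is an open subgroup $I'$ of the inertia group, normal in $G_{F_a}$, on which all their parameters are trivial. Let $L$ be the fixed field of the closed subgroup generated by $I'$ and $w$. It is finite over $F_a$, its inertia group is $I'$, and $w$ is a Frobenius element of $G_L$.

The function $\Pi_a\mapsto\iota^{-1}\tr\rec^T_{F_a}(\Pi_a)(w)$ is a regular function of the supercuspidal support. It is therefore given by an element of the Bernstein centre \cite{Ber84}, as in \cite[\S3]{Sch13}. After enlarging $E$ and multiplying by a power $p^e$, we obtain from it an operator $z\in\cH$.

Let $\mathcal S$ be the set of places of $F$ above primes $q\nmid p\ell$ such that $q$ splits in $F_0$, $F$ and $\pi$ are unramified above $q$, and $K_q=\G(\Z_q)$. This set has density one. For $v\in\mathcal S$ let $T_v$ be the double coset of $\mathrm{diag}(\varpi_v,1,\dots,1)\in\GL_{2n}(F_v)$. Its eigenvalue on an unramified representation is the trace of $\Frob_v$ in the Tate-normalised parameter. Let $\T\subset\cH$ be generated by $z$ and the $T_v$. By Proposition \ref{prop:eisenstein} and the defining property of $r_{\pi',\iota}$ \cite[Theorem A]{HLTT}, there occurs in $H^*_\partial(Y_K,\cF_E)$ a system $x\colon\T\to\cO$ with
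\[
x(T_v)=\tr\rho(\Frob_v),\qquad x(z)=p^e\tr\sigma_a(w).
\]

\emph{Step 2: the congruence.} Let $m\geq1$. By Theorem \ref{thm:congruence}, $x$ induces a map $x_m\colon\T/I_r\to\cO/p^m$ for some $r$. The algebra $\T$ acts by a character on each of the modules $(\Pi^{\infty,\ell})^{K(r)^\ell}$ of Proposition \ref{prop:automorphic}. Keeping those $\Pi$ whose character factors through $\T/I_r$, we obtain an embedding of $\T/I_r$ in a finite product $\prod_\Pi\Qpbar$. Each $\Pi$ has $\Pi_a^{K_a}\neq0$. By Theorem \ref{thm:selfdual}, each $\rho_\Pi|_{G_L}$ is semistable, with Hodge--Tate weights independent of $\Pi$ and $m$. Under the embedding,
\[
T_v=(\tr\rho_\Pi(\Frob_v))_\Pi,\qquad z=\bigl(p^e\tr\WD(\rho_\Pi|_{G_L})(w)\bigr)_\Pi .
\]
Put $t=(\tr\rho_\Pi)_\Pi$. As $\T/I_r$ is compact, the Chebotarev density theorem shows that
\begin{equation}\label{eq:key}
t(b)\in\T/I_r\quad\text{and}\quad x_m(t(b))\equiv\tr\rho(b)\pmod{p^m}\qquad\text{for all }b\in\cO[G_F].
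\end{equation}

\emph{Step 3: the invariants of $\rho$.} Since $m$ is arbitrary, \eqref{eq:key} and Proposition \ref{prop:limit} show that $\rho|_{G_L}$ is semistable, with weights in any interval $\mathcal I$ containing those of the $\rho_\Pi$. We may therefore apply Proposition \ref{prop:trace} to the set consisting of $\rho$ and the $\rho_\Pi$. The constant $C$ is independent of $m$.

If $\phi$ is the multiplicity of a Hodge--Tate weight, then $t(b)$ is the scalar $p^C\phi(\rho_\Pi)$. So \eqref{eq:key} gives $p^C\phi(\rho)\equiv p^C\phi(\rho_\Pi)\pmod{p^m}$. If $\phi$ is the trace of Frobenius, then $p^et(b)=p^Cz$. So \eqref{eq:key} gives $p^{e+C}\phi(\rho)\equiv p^Cx(z)\pmod{p^m}$. Letting $m\to\infty$, we find for all $\tau\colon F_a\to\Qpbar$ that
\begin{equation}\label{eq:final}
\HT_\tau(\rho)=\{\widetilde\lambda_{\tau,i}+2n-i:1\leq i\leq2n\},\qquad \tr\WD(\rho|_{G_{F_a}})(w)=\tr\sigma_a(w).
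\end{equation}

\emph{Step 4: separating the summands.} The representation $\rho_1|_{G_{F_a}}$ is de Rham, being a twist of a summand of $\rho|_{G_{F_a}}$, and the same holds for $\rho_2$. The identities \eqref{eq:final} hold for every large $N$. For large $N$, the $n$ smallest elements on the two sides of the first identity are $\HT_\tau(\rho_1)-N$ and $\{\lambda_{\iota\tau,i}+n-i-N\}$. This proves (1). The second identity reads
\[
|w|^N\bigl(\tr\WD(\rho_1|_{G_{F_a}})(w)-\tr\sigma_{1,a}(w)\bigr)+|w|^{-N}\bigl(\tr\WD(\rho_2|_{G_{F_a}})(w)-\tr\sigma_{2,a}(w)\bigr)=0 .
\]
As $|w|\neq1$, two values of $N$ show that both brackets vanish. Thus $\WD(\rho_1|_{G_{F_a}})$ and $\sigma_{1,a}$ have the same trace on every lift of a positive power of Frobenius. For arbitrary $w\in W_{F_a}$, the difference of their traces on $w\Frob_a^k$ satisfies a linear recurrence in $k\in\Z$ with non-zero constant term. It vanishes for large $k$, hence for $k=0$. The two representations therefore have the same semi-simplification, which proves (2).
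\end{proof}

\end{document}
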